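\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Pro}{\mathbb P}
\newcommand{\Or}{\mathcal O}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Vb}{\overline V}
\newcommand{\Vo}{V^{\circ}}
\newcommand{\rd}{\mathrm{d}}

\begin{document}

\title[Integer points on plane curves]{Integer points on plane curves, fibre powers, and a conjecture of Schmidt}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Schmidt \cite{Schmidt} conjectured in 1992 that a plane curve of positive genus, given by an equation of degree $d$ with integer coefficients of size at most $H$, has $O_{d,\varepsilon}(H^{\varepsilon})$ integer points for every $\varepsilon>0$. This paper deduces his conjecture from the truncated form of Vojta's inequality, which was recently established in \cite{OA}. We also show that the number of integer points on a minimal Weierstrass equation over $\Q$ is bounded by an absolute constant.

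The argument looks at $M$ integer points at once. Together they form a single point on the $M$th fibre power of a family of curves. This point meets the boundary only at bad primes, and these are the same for all $M$ points. In a truncated counting function they therefore cost $O(\log H)$, with a constant that does not depend on $M$. On the other hand, if the $M$ points are congruent modulo an auxiliary prime $p$, then blowing up the diagonal adds about $M\log p$ to the height in Vojta's inequality. For $p$ near $H^{\varepsilon}$ and $M$ large, the inequality fails, so the points satisfy a polynomial equation
\begin{equation}\label{introPhi}
\Phi(P_1,\ldots,P_M)=0
\end{equation}
which depends neither on $p$ nor on the member of the family. Such an equation bounds the number of points in each residue class.

To state the result, call a polynomial $F\in\Qb[x,y]$ \emph{hyperbolic} if it is irreducible and the normalisation of the affine curve $F=0$ is a complete curve of genus $g$ with $n$ points removed, where $2g-2+n>0$. Every curve of positive genus qualifies. Let $H(F)=\exp h(F)$ be the absolute height of the coefficients of $F$, viewed as a point of projective space.

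\begin{thm}\label{thmSchmidt}
Let $d,\delta\geq1$ and $\varepsilon>0$. There is a constant $C=C(d,\delta,\varepsilon)$ with the following property. Let $K$ be a number field of degree at most $\delta$ and discriminant $\Delta_K$, let $S$ be a finite set of rational primes, and let $F\in K[x,y]$ be hyperbolic of degree at most $d$. Then
$$\#\big\{(x,y)\in\Or_K[S^{-1}]^2: F(x,y)=0\big\}\ \leq\ C\,\Big(H(F)\,|\Delta_K|\prod_{p\in S}p\Big)^{\varepsilon}\ .$$
\end{thm}

Schmidt's conjecture is the case $K=\Q$, $S=\emptyset$, $g\geq1$.

Vojta's inequality, stated as theorem \ref{thmVojta} below, is the only input which is not classical. We quote it from the preprint \cite{OA} and do not reprove it. A reader who does not wish to rely on such a recent source should read our theorems as consequences of Vojta's conjecture \cite{Vojta}.

\subsection{Main example: elliptic curves}
For Weierstrass equations one can do without the auxiliary prime. Let $A,B\in\Z$ with $4A^3+27B^2\neq0$. Call an integer solution of
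\begin{equation}\label{Weier}
y^2=x^3+Ax+B
\end{equation}
\emph{primitive} if there is no prime $p$ such that $p^2\mid x$, $p^3\mid y$ and $p^4\mid A$.

\begin{thm}\label{thmUniform}
There is an absolute constant $C_0$ such that every equation \eqref{Weier} has at most $C_0$ primitive integer solutions.
\end{thm}

\begin{cor}\label{corMinimal}
Let $u_0$ be the largest integer with $u_0^4\mid A$ and $u_0^6\mid B$. Then \eqref{Weier} has at most $C_0\tau(u_0)$ integer solutions, where $\tau$ is the divisor function. A global minimal Weierstrass equation over $\Q$ has at most $4C_0$ integer solutions.
\end{cor}

No uniform bound holds for all integer solutions of \eqref{Weier}, as one sees by clearing the denominators of many rational points on a curve of positive rank.

\subsection{Earlier work}
The essential case of Schmidt's conjecture is genus one. In genus at least two, Caporaso, Harris and Mazur \cite{CHM} showed that the Bombieri--Lang conjecture bounds even the number of rational points uniformly.

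For \eqref{Weier}, with discriminant $\Delta$, Helfgott and Venkatesh \cite{HV} obtained the bound $O(|\Delta|^{0.201})$. This was improved to $O(|\Delta|^{0.112})$ in \cite{BSTTTZ}, which is the best general bound known to us. Hindry and Silverman \cite{HiSi} deduced from Szpiro's conjecture that a minimal equation of rank $r$ has at most $C^{1+r}$ integer points. Together with the bound $r=O(\log H)$ from descent, this gives only a fixed power of $H$.

Abramovich \cite{Abr} showed that the Lang--Vojta conjecture gives a uniform bound for the \emph{stably} integral points of an elliptic curve; see also \cite{Pac}. This covers minimal equations of semistable curves. At a prime of additive reduction, however, an integer point need not be stably integral, and corollary \ref{corMinimal} removes the restriction.

The use of fibre powers to obtain uniformity comes from \cite{CHM,Abr}, and Ih \cite{Ih} combined it with Vojta's conjecture to bound heights in families. Applying Vojta's inequality on a blow-up to detect congruences is an idea of Silverman \cite{SilGcd}. Sorting points by their residues modulo an auxiliary prime is the first step of Heath-Brown's determinant method \cite{HB}. It was used with a small auxiliary prime to obtain subpolynomial bounds on moduli spaces in \cite{ELV}.

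\section{Motivation: a single curve}

This section is not used in the proofs. Fix a smooth complete curve $\overline C$ and a finite set of points $\Sigma$ such that $\psi=\omega_{\overline C}(\Sigma)$ is ample. Let $X$ be the blow-up of $\overline C{}^M$ along the small diagonal, with exceptional divisor $E$. Away from the boundary, its logarithmic canonical class is
$$p_1^*\psi+\cdots+p_M^*\psi+(M-2)E\ .$$
If $P_1,\ldots,P_M$ are $S$-integral and congruent modulo $p$, then $E$ contributes at least $(M-2)\log p$ to the height. Outside an exceptional set, Vojta's inequality bounds this by roughly $\sum_{q\in S}\log q$.

Now let the curve vary. Each term $O(1)$ in the theory of heights becomes a term $O(\log H)$. If there were one such error for each of the $M$ points, the errors would swamp the gain of $M\varepsilon\log H$. The remedy is to measure heights on the family of stable curves. There $\psi$ is nef, and the comparison with the canonical class of the fibre power has no error term in the base at all (lemma \ref{lemForms}). What remains is the cost of the bad primes and of the field over which the stable family is reached. Both are paid once.

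\section{Background on heights}

\subsection{Conventions}\label{sectHeights}
All number fields lie in a fixed $\Qb$. Heights $h_{\mathcal L}$ are absolute and logarithmic, and are defined up to bounded functions on the set of algebraic points. We use the following standard facts \cite{BG}.

\begin{enumerate}
\item Heights are additive and functorial. The height of an ample class is bounded below. The height of an effective divisor is bounded below outside its support.
\item If $G$ is big, then for every $\mathcal L$ there is a constant $c$ such that $h_{\mathcal L}\leq c\,h_G+O(1)$ outside a proper closed subset. If $\Lambda$ is ample and $\phi$ is a morphism from an open subset to projective space, then $h\circ\phi\leq c\,h_{\Lambda}+O(1)$ on that subset, for some $c$.
\item Put $\rd(L)=\log|\Delta_L|/[L:\Q]$. This function increases with $L$, and satisfies $\rd(LL')\leq\rd(L)+\rd(L')$. If $v$ is a point of projective space of degree $e$ over $\Q$, then $\rd(\Q(v))\leq(2e-2)h(v)+\log e$, by \cite[Theorem 2]{SilLow}.
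\end{enumerate}

\subsection{Contact with a divisor}
Let $X$ be a projective variety over a number field $k$, and let $E$ be an effective Cartier divisor on $X$. Extend them to a projective scheme and an effective Cartier divisor over $\Or_k[1/N]$, for some integer $N\geq 1$. Let $x\in X(L)$ lie outside $E$. We say that $x$ \emph{meets $E$} at a finite place $w\nmid N$ of $L$ if its reduction at $w$ lies on the extended divisor. The decomposition of heights into local terms gives
\begin{equation}\label{contact}
\frac{1}{[L:\Q]}\sum_{x\text{ meets }E\text{ at }w}\log \mathrm{Norm}(w)\ \leq\ h_E(x)+O(1)\ ,
\end{equation}
where the $O(1)$ is independent of $L$ and $x$.

The \emph{truncated counting function} $N^{(1)}(E,x)$ is the left-hand side of \eqref{contact} for $L=k(x)$. Up to $O(1)$ it does not depend on the choices made. If $x$ meets $E$ only above a finite set $T$ of rational primes, then
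\begin{equation}\label{N1bound}
N^{(1)}(E,x)\leq\sum_{p\in T}\log p\ .
\end{equation}

\subsection{Vojta's inequality}
The following was conjectured by Vojta \cite[Conjecture 2.3]{Vojta} and is proved in \cite[Theorem A]{OA}. See \cite{Krav} for another application, and for references to an independent proof of a form of the inequality.

\begin{thm}\label{thmVojta}
Let $X$ be a smooth projective geometrically integral variety over a number field $k$. Let $D$ be a simple normal crossings divisor and $G$ a big line bundle on $X$. Let $r\geq1$ and $\eta>0$. There is a proper closed subset $Z\subset X$, containing $D$, such that
$$h_{K_X+D}(x)\ \leq\ N^{(1)}(D,x)+\rd(k(x))+\eta\,h_G(x)+O(1)$$
for all $x\in X(\Qb)$ outside $Z$ with $[k(x):k]\leq r$.
\end{thm}

Both $Z$ and the $O(1)$ may depend on all the data, including $k$ and $r$.

\section{Background on stable families}

\subsection{Definition}
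Fix $g\geq0$ and $n\geq1$ with $2g-2+n>0$.

\begin{defn}
A \emph{stable family} over a number field $k$ consists of:
\begin{enumerate}
\item a geometrically integral projective variety $\Vb$, with a very ample line bundle $\Lambda$;
\item a stable $n$-pointed curve $f:\Cc\to\Vb$ of genus $g$, whose marked sections have union $\Sigma$;
\item a smooth affine dense open set $\Vo\subset\Vb$ over which $f$ is smooth, with units $t_1,\ldots,t_m$ on $\Vo$ which form a transcendence basis of $k(\Vb)$.
\end{enumerate}
\end{defn}

Given (1) and (2) with smooth generic fibre, every sufficiently small affine open set satisfies (3). We normalise $h_{\Lambda}\geq0$ to be the height in the embedding defined by $\Lambda$.

The variety $U=f^{-1}(\Vo)\setminus\Sigma$ is smooth and affine, and its fibres $U_v$ are geometrically irreducible curves. Fix a closed embedding $U\subset\A^s$ whose first $r$ coordinates come from a closed embedding $\Vo\subset\A^r$. A point of $U(L)$ is \emph{integral outside $T$} if its $s$ coordinates are integral at all finite places of $L$ not above $T$. Two points which are integral at $w$ are \emph{congruent modulo $w$} if their coordinates are.

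\subsection{Positivity}
Let $\psi=\omega_{\Cc/\Vb}(\Sigma)$. By stability it is ample relative to $\Vb$. It is also nef. Indeed, the universal curve over $\overline{\mathcal M}_{g,n}$ is $\overline{\mathcal M}_{g,n+1}$, and $\psi$ is the pull-back of the cotangent class at the last marked point, which is nef \cite[Chapter XIV]{ACG}. The class $\psi+\theta f^*\Lambda$ is ample for large $\theta$, and the sum of a nef and an ample class is ample. Hence
\begin{equation}\label{ample}
\psi+\theta f^*\Lambda\quad\hbox{is ample for every rational }\theta>0\ .
\end{equation}

\subsection{Plane curves}
Let $\Pro_d$ be the projective space of non-zero polynomials in $x,y$ of degree at most $d$, up to scalars.

\begin{lem}\label{lemFamily}
Let $V\subset\Pro_d$ be an irreducible closed subvariety over $\Qb$ in which the hyperbolic polynomials are Zariski dense. There exist a stable family over a number field $k$, a morphism $v\mapsto F_v$ from $\Vb$ onto $V$ with finite fibres on $\Vo$, and a finite morphism $\nu:U\to\A^2\times\Vo$ over $\Vo$, such that for all $v\in\Vo(\Qb)$:
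\begin{enumerate}
\item $F_v$ is irreducible, and $\nu_v$ is the normalisation of the curve $F_v=0$;
\item $h_{\Lambda}(v)\leq c_0\,(1+h(F_v))$, for a constant $c_0$.
\end{enumerate}
\end{lem}

\begin{proof}
Absolute irreducibility is a constructible condition, so it holds at the generic point of $V$. Over a finite extension of $\Qb(V)$, the normalisation of the generic curve is a smooth complete geometrically connected curve of some genus $g$, minus $n\geq1$ rational points. Spread this out over a variety $\Vo$ which is quasi-finite over $V$. After shrinking $\Vo$, the complete curves are smooth, the $n$ sections are disjoint, $\nu$ is finite, and each $\nu_v$ is birational onto the integral curve $F_v=0$. This gives (1). Some $F_v$ is hyperbolic, so $2g-2+n>0$.

The stack $\overline{\mathcal M}_{g,n}$ is proper and admits a finite surjective morphism from a scheme $\mathcal N$ \cite[Th\'eor\`eme 16.6]{LMB}. After a further finite extension of the function field, the generic curve defines a point of $\mathcal N$. Take the closure of the corresponding point of $V\times\mathcal N$, together with its image in a projective model of the extension field, and apply Chow's lemma. We obtain a projective variety $\Vb$, generically finite over $V$, over which the generic curve extends to a stable curve. The pull-back of $\Or(1)$ from $\Pro_d$ is big on $\Vb$, so (2) holds on a dense open set by \S\ref{sectHeights}(2). Replace $\Vo$ by a small enough affine open subset of $\Vb$. All these data are defined over some number field.
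\end{proof}

\subsection{Lifting integral points}
For $K,S,F$ as in theorem \ref{thmSchmidt}, put
$$\Hh=1+h(F)+\rd(K)+\sum_{p\in S}\log p\ .$$
For a number field $L$, a point $v\in\Vo(L)$ and a finite set $T$ of rational primes, put
$$\ell(L,v,T)=\rd(L)+h_{\Lambda}(v)+\sum_{p\in T}\log p\ .$$

\begin{lem}\label{lemLift}
Fix a family as in lemma \ref{lemFamily}, and fix $\delta$. There are constants $\delta',c\geq1$ with the following property. Let $K,S,F$ be as in theorem \ref{thmSchmidt}, and suppose that $F=F_v$ in $\Pro_d$ for some $v\in\Vo(\Qb)$. Then the field $L=K\cdot k(v)$ has degree at most $\delta'$, and there is a finite set $T$ with
$$\ell(L,v,T)\leq c\,\Hh$$
such that every non-singular point of $F=0$ in $\Or_K[S^{-1}]^2$ lifts to a unique point of $U_v(L)$, and this point is integral outside $T$.
\end{lem}

\begin{proof}
The fibres of $v\mapsto F_v$ on $\Vo$ have at most $e$ points, for some $e$. The fibre above $F$ is stable under the Galois group of $Kk$, so we may take $\delta'=e\,\delta\,[k:\Q]$. By \S\ref{sectHeights}(3) and lemma \ref{lemFamily}(2),
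$$\rd(L)\leq\rd(K)+\rd(k)+2\delta'h_{\Lambda}(v)+\log\delta'=O(\Hh)\ .$$
The map $\nu_v$ is defined over $L$ and is an isomorphism above the non-singular locus. This gives the unique lifts.

Since $\nu$ is finite, each coordinate on $U$ satisfies a monic equation whose coefficients are polynomials over $k$ in $x$, $y$ and the $r$ coordinates of $\Vo$. Let $N_0$ be a common denominator for these polynomials. Let $T_v$ be the set of primes below a place of $L$ at which a coordinate of $v$ is not integral. Each $p\in T_v$ contributes at least $(\log p)/\delta'$ to the height of $v\in\A^r$, and this height is $O(\Hh)$ by \S\ref{sectHeights}(2). We may therefore take $T=S\cup T_v\cup\{p:p\mid N_0\}$.
\end{proof}

\section{Fibre powers}\label{sectPowers}

Fix a stable family and an integer $M\geq3$.

\subsection{A compactification}
Let $U_M$ be the $M$th fibre power of $U$ over $\Vo$. It is smooth, affine and geometrically integral, of dimension $m+M$. The small diagonal $\{P_1=\cdots=P_M\}$ is smooth of codimension $M-1$. Let $\widetilde U\to U_M$ be its blow-up.

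By resolution of singularities, there is a smooth projective variety $X\supset\widetilde U$ such that $D=X\setminus\widetilde U$ is a simple normal crossings divisor and the $M$ projections extend to morphisms $p_i:X\to\Cc$. Write $\pi=f\circ p_i$, which is independent of $i$. Let $E$ be the closure in $X$ of the exceptional divisor.

\begin{lem}\label{lemForms}
There is an effective divisor $R$ on $X$ such that
$$K_X+D\ \sim\ \sum_{i=1}^Mp_i^*\psi+(M-2)E+R\ .$$
\end{lem}

\begin{proof}
Let $\sigma=d\log t_1\wedge\cdots\wedge d\log t_m$, a non-zero form of top degree on $\Vo$. On $U$ we have $\psi=\Omega^1_{U/\Vo}$. On $U_M$, define a non-zero morphism from $\bigotimes_ip_i^*\psi$ to the canonical bundle by
\begin{equation}\label{wedge}
\alpha_1\otimes\cdots\otimes\alpha_M\ \longmapsto\ \pi^*\sigma\wedge p_1^*\tilde\alpha_1\wedge\cdots\wedge p_M^*\tilde\alpha_M\ ,
\end{equation}
where $\tilde\alpha_i$ is a local lift of $\alpha_i$ to $\Omega^1_U$. The choice of lifts does not matter, because $\sigma$ has top degree. The pull-back of \eqref{wedge} to $\widetilde U$ vanishes to order at least $M-2$ along the exceptional divisor, since the centre of the blow-up has codimension $M-1$.

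It remains to show that \eqref{wedge} extends to a morphism $\bigotimes_ip_i^*\psi\to\omega_X(D)$ on $X$. This can be checked in the complex topology. Near any point of $\Cc$, the bundle $\psi$ has a generator of one of the following kinds:
\begin{enumerate}
\item $d\xi$, at a smooth unmarked point of a fibre, where $\xi$ is a relative coordinate;
\item $d\xi/\xi$, at a marked point, where $\xi$ is an equation of the section;
\item $d\xi/\xi$, at a node, where $\Cc$ is given by $\xi\xi'=\lambda$ for a function $\lambda$ on the base.
\end{enumerate}
In cases (2) and (3), $\xi$ does not vanish on $U$. In case (3) this holds because the fibres with $\lambda=0$ are singular, and so do not lie over $\Vo$. Thus $p_i^*\xi$ has zeros only along $D$, and $d\log p_i^*\xi$ is a section of $\Omega^1_X(\log D)$. So is $d(p_i^*\xi)$ in case (1). The same is true of each $d\log\pi^*t_j$, since $\pi^*t_j$ is a unit outside $D$. Hence \eqref{wedge} sends a local generator to a wedge product of $m+M$ logarithmic one-forms, which is a section of $\omega_X(D)$.
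\end{proof}

\begin{lem}\label{lemBig}
The class $G=\sum_ip_i^*\psi+\pi^*\Lambda$ is big on $X$.
\end{lem}

\begin{proof}
We have $G=\sum_ip_i^*\big(\psi+\frac1Mf^*\Lambda\big)$. By \eqref{ample}, this is the pull-back of an ample class under $(p_1,\ldots,p_M):X\to\Cc^M$, which is generically injective.
\end{proof}

\subsection{Avoiding a closed subset}

\begin{lem}\label{lemGrid}
Let $Z_M\subset U_M$ be a proper closed subset. There are a dense open set $V_M\subset\Vo$ and a constant $\kappa$ with the following property. If $v\in V_M(\Qb)$, and $\Pp\subset U_v(\Qb)$ has more than $\kappa$ elements, then $\Pp^M$ is not contained in $Z_M$.
\end{lem}

\begin{proof}
Choose a polynomial $\Phi$ in the coordinates which vanishes on $Z_M$ but not on $U_M$. Let $V_M$ be the image in $\Vo$ of the set where $\Phi\neq0$. It is open because $U_M\to\Vo$ is smooth. Put $\kappa=\deg\Phi\cdot\deg U$. Each $U_v$ is an irreducible linear section of $U\subset\A^s$. By B\'ezout's theorem, a polynomial of degree at most $\deg\Phi$ either vanishes on $U_v$ or has at most $\kappa$ zeros on it.

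For $v\in V_M$, start with a tuple in $U_v^M$ at which $\Phi\neq0$. As a function of the first entry alone, $\Phi$ has at most $\kappa$ zeros. So we can replace that entry by an element of $\Pp$ and keep $\Phi\neq0$. Do the same for each of the other entries in turn.
\end{proof}

\section{Main argument}

\subsection{Many points on one fibre}

\begin{prop}\label{propMain}
Fix a stable family over $k$, and integers $\delta'\geq1$ and $M\geq3$. There are a dense open set $V_M\subset\Vo$, an integer $N_M\geq1$ and constants $\kappa,c_M\geq0$ with the following property.

Let $L\supset k$ have degree at most $\delta'$ over $\Q$, and let $v\in V_M(L)$. Let $\Pp\subset U_v(L)$ be a set of more than $\kappa$ points, all integral outside a finite set $T$. Write $\ell=\ell(L,v,T)$.
\begin{enumerate}
\item Some $P\in\Pp$ satisfies $M\,h_{\psi}(P)\leq2\ell+c_M$.
\item Suppose that the points of $\Pp$ are all congruent modulo a place $w$ of $L$, lying above a prime $p\notin T$ with $p\nmid N_M$. Then
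$$(M-2)\log p\ \leq\ \delta'(\ell+c_M)\ .$$
\end{enumerate}
\end{prop}

\begin{proof}
In this proof, the terms $O(1)$ depend only on the family, $\delta'$ and $M$.

Apply theorem \ref{thmVojta} to the pair $(X,D)$ of \S\ref{sectPowers}, with the big class $G$ of lemma \ref{lemBig}, degree bound $\delta'$, and $\eta=1/2$. Let $Z$ be the exceptional set. Let $Z_M$ be the image in $U_M$ of $(Z\cup E\cup R)\cap\widetilde U$. It is a proper closed subset containing the diagonal. Take $V_M$ and $\kappa$ from lemma \ref{lemGrid}.

Choose $N_M$ so that the constructions of \S\ref{sectPowers} spread out over $\Or_k[1/N_M]$, in the following sense. The model of $U_M$ is its closure in the affine space $\A^{sM}$. The model of $\widetilde U$ is the blow-up of the ideal generated by the differences between the coordinates of the $P_i$. It is the complement of the extension of $D$ in a projective model of $X$, and the extension of $E$ restricts on it to the exceptional divisor.

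By lemma \ref{lemGrid} there is a tuple $(P_1,\ldots,P_M)\in\Pp^M$ outside $Z_M$. It lifts to a point $x\in X(L)$ outside $Z\cup E\cup R$. At a place of $L$ which is prime to $N_M$ and not above $T$, the tuple is an integral point of the model of $U_M$. Blow-ups are proper, so $x$ is then an integral point of the model of $\widetilde U$, and does not meet $D$. By \eqref{N1bound} and theorem \ref{thmVojta},
$$h_{K_X+D}(x)\leq\sum_{q\in T}\log q+\rd(L)+\frac12\sum_ih_{\psi}(P_i)+\frac12h_{\Lambda}(v)+O(1)\ .$$
On the other hand, since $x\notin R$, lemma \ref{lemForms} gives
$$h_{K_X+D}(x)\geq\sum_ih_{\psi}(P_i)+(M-2)h_E(x)-O(1)\ .$$
Combining the two, we obtain
\begin{equation}\label{key}
\frac12\sum_ih_{\psi}(P_i)+(M-2)h_E(x)\ \leq\ \ell-\frac12h_{\Lambda}(v)+O(1)\ .
\end{equation}

For (1), use $h_E(x)\geq-O(1)$ and $h_{\Lambda}\geq0$ in \eqref{key}, and take the point $P_i$ of least height.

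For (2), apply \eqref{ample} with $\theta=1/M$ to get $\sum_ih_{\psi}(P_i)\geq-h_{\Lambda}(v)-O(1)$. Then \eqref{key} becomes $(M-2)h_E(x)\leq\ell+O(1)$. The $P_i$ are congruent modulo $w$, so $x$ meets $E$ at $w$. By \eqref{contact}, $h_E(x)\geq(\log p)/\delta'-O(1)$.
\end{proof}

\subsection{Proof of theorem \ref{thmSchmidt}}
Fix $d,\delta,\varepsilon$. For every irreducible closed $V\subset\Pro_d$ over $\Qb$, we prove a bound $O_V(e^{\varepsilon\Hh})$ for all $K,S,F$ with $F\in V$. The theorem is the case $V=\Pro_d$.

We use induction on $\dim V$. A proper closed subset of $V$ has finitely many irreducible components, each of smaller dimension, and is empty if $V$ is a point. So it is enough to treat the polynomials in some dense open subset of $V$. In particular, we may assume that the hyperbolic polynomials are dense in $V$.

Take a family as in lemma \ref{lemFamily}, and constants $\delta',c$ as in lemma \ref{lemLift}. These, and the number $s$ of coordinates on $U$, are fixed before $M$ is chosen. Put $\varepsilon_1=\varepsilon/(s\delta')$, and choose $M\geq3$ such that
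$$(M-2)\,\varepsilon_1\ \geq\ \delta'c\ .$$
Let $V_M,N_M,\kappa,c_M$ be given by proposition \ref{propMain}. The image of $V_M$ contains a dense open subset of $V$, so we may assume that $F=F_v$ with $v\in V_M(\Qb)$. Let $L$ and $T$ be as in lemma \ref{lemLift}, so that $\ell\leq c\Hh$.

We next choose the auxiliary prime. Put $Y=\gamma\exp(\varepsilon_1\Hh)$, where $\gamma$ is a constant, independent of $K,S,F$, so large that
$$(M-2)\log\gamma>\delta'c_M\ ,\qquad\gamma\varepsilon_1>2(c+\log N_M)\ ,$$
and that $\sum_{y<p\leq2y}\log p\geq y/2$ for all $y\geq\gamma$. Since $\Hh\geq1$,
$$Y/2\ \geq\ \gamma\varepsilon_1\Hh/2\ >\ c\Hh+\log N_M\ \geq\ \sum_{q\in T}\log q+\log N_M\ .$$
Hence there is a prime $p\in(Y,2Y]$ which does not lie in $T$ and does not divide $N_M$. It satisfies
\begin{equation}\label{plarge}
(M-2)\log p\ >\ \delta'c_M+\delta'c\Hh\ \geq\ \delta'(\ell+c_M)\ .
\end{equation}

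The curve $F=0$ has at most $d^2$ singular points. Lift the other solutions to $U_v(L)$, and sort them by their residues modulo a place $w$ above $p$. By \eqref{plarge} and proposition \ref{propMain}(2), each class contains at most $\kappa$ points. The residue field has at most $p^{\delta'}$ elements, so there are at most $p^{s\delta'}$ classes. The total number of solutions is therefore at most
$$d^2+\kappa(2Y)^{s\delta'}=d^2+\kappa(2\gamma)^{s\delta'}e^{\varepsilon\Hh}\ .\eqno\qed$$

\subsection{Discussion}
\begin{enumerate}
\item The polynomial $\Phi$ of lemma \ref{lemGrid} is the equation \eqref{introPhi}. It depends on $V$, $\delta$ and $\varepsilon$, but not on $K$, $S$, $F$ or $p$.
\item The truncation in theorem \ref{thmVojta} is essential. At a bad prime, each of the $M$ points may approach the boundary of the stable model, so the untruncated counting function can grow with $M$.
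\item We never need the family to vary in moduli, since \eqref{ample} uses only that $\psi$ is nef. Families of twists are treated with all the others, and the twist is absorbed by $\ell$.
\item The argument gives no explicit value for $C$ or $C_0$. These depend on the exceptional sets in theorem \ref{thmVojta}.
\end{enumerate}

\section{Application: Weierstrass equations}

We now use part (1) of proposition \ref{propMain}. The point is that a primitive solution of \eqref{Weier} has $\psi$-height at least a fixed multiple of the height of the equation.

\subsection{The height of a primitive solution}
Consider a family as in lemma \ref{lemFamily} in which, for every $v\in\Vo$, we have $F_v=y^2-x^3-Ax-B$ with $4A^3+27B^2\neq0$. Then $g=n=1$, and $U_v$ is the affine Weierstrass curve.

\begin{lem}\label{lemPsi}
For $P=(x,y)\in U_v(\Qb)$ we have
$$12\,h_{\psi}(P)=h(x^6:y^4:A^3)+O(1)\ .$$
\end{lem}

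\begin{proof}
Put $\varpi=dx/y$. We claim that $x^6\varpi^{12}$, $y^4\varpi^{12}$ and $A^3\varpi^{12}$ extend to sections of $\psi^{\otimes12}$ on $\Cc$ with no common zero. The lemma then follows from functoriality.

A stable one-pointed curve of genus one is smooth, or irreducible with one node. Locally on $\Vb$, the curve $\Cc$ therefore has an equation $y'^2=x'^3+A'x'+B'$, where $\Sigma$ is the section at infinity and $\varpi'=dx'/y'$ generates $\omega_{\Cc/\Vb}$ \cite{Del}. On the generic fibre,
$$x=u^2x'\ ,\qquad y=u^3y'\ ,\qquad A=u^4A'\ ,\qquad\varpi=u^{-1}\varpi'$$
for a rational function $u$ on the base. The three sections are thus unchanged on replacing $x,y,A,\varpi$ by $x',y',A',\varpi'$. They are regular, because $x'^6$ and $y'^4$ have poles of order exactly $12$ along $\Sigma$. For the same reason, the first two do not vanish on $\Sigma$. A common zero elsewhere would force $A'=B'=0$, and hence a cuspidal fibre.
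\end{proof}

\begin{lem}\label{lemPrim}
Let $(x,y)$ be a primitive integer solution of \eqref{Weier} with $xy\neq0$. Then
$$\log\max(1,|A|,|B|)\ \leq\ 10\,h(x^6:y^4:A^3)+\log3\ .$$
\end{lem}

\begin{proof}
Let $\mu=\max(x^6,y^4,|A|^3)$ and $e=\gcd(x^6,y^4,A^3)$. The multiplicative height of the point $(x^6:y^4:A^3)$ is $H_0=\mu/e$.

Let $p$ be a prime dividing $e$. By primitivity, $v_p(x)\leq1$ or $v_p(y)\leq2$ or $v_p(A)\leq3$. Hence $1\leq v_p(e)\leq9$. In particular $v_p(e)$ is not a multiple of $12$, so it cannot equal both $6v_p(x)$ and $4v_p(y)$. It follows that $p$ divides the positive integer $(x^6/e)(y^4/e)$, which is at most $H_0^2$.

Therefore $e\leq H_0^{18}$ and $\mu\leq H_0^{19}$. Finally $|A|\leq\mu^{1/3}$, and $|B|=|y^2-x^3-Ax|\leq3\mu^{1/2}$.
\end{proof}

\subsection{Proof of theorem \ref{thmUniform}}
The non-singular Weierstrass polynomials form a locally closed subset of $\Pro_3$. We bound the number of primitive solutions for those with integer coefficients lying in an irreducible closed set $V\subset\Pro_3$, by induction on $\dim V$. As before, we may discard any proper closed subset of $V$, and so may assume that these polynomials are dense in $V$.

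Take a family as in lemma \ref{lemFamily}, and shrink $\Vo$ so that every $F_v$ is a non-singular Weierstrass polynomial. Let $\delta',c$ be given by lemma \ref{lemLift} for $\delta=1$. We take $K=\Q$ and $S=\emptyset$, so that $\Hh=1+h(F)$, where $h(F)=\log\max(1,|A|,|B|)$. By lemmas \ref{lemPsi} and \ref{lemPrim}, every primitive solution $P$ with $xy\neq0$ satisfies
\begin{equation}\label{lower}
h_{\psi}(P)\ \geq\ \frac{h(F)}{120}-c_1\ ,
\end{equation}
where $c_1$ depends only on the family.

Choose $M\geq120(2c+1)$ and apply proposition \ref{propMain}. We may assume that $F=F_v$ with $v\in V_M(\Qb)$. At most five solutions have $xy=0$. If there are more than $\kappa$ other primitive solutions, then \eqref{lower} and proposition \ref{propMain}(1) give
$$(2c+1)\,h(F)-Mc_1\ \leq\ 2c\,(1+h(F))+c_M\ .$$
This bounds $h(F)$. So all but finitely many of the equations under consideration have at most $\kappa+5$ primitive solutions. Each of the remaining ones has finitely many integer solutions, by Siegel's theorem. \qed

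\subsection{Proof of corollary \ref{corMinimal}}
Let $(x,y)$ be an integer solution of \eqref{Weier}. The integers $x,y,A$ are not all zero, so there is a largest $u\geq1$ with $u^2\mid x$, $u^3\mid y$ and $u^4\mid A$. Then $u^6\mid B$, so $u$ divides $u_0$. Moreover $(x/u^2,y/u^3)$ is a primitive solution of the equation with coefficients $A/u^4$ and $B/u^6$. Summing over the divisors of $u_0$ gives the first assertion.

Now take a global minimal equation, with the usual invariants $a_i,b_i,c_4,c_6,\Delta$. The map
$$(x,y)\mapsto\big(36x+3b_2,\ 108(2y+a_1x+a_3)\big)$$
embeds its integer solutions in those of \eqref{Weier} with $A=-27c_4$ and $B=-54c_6$. The latter equation has discriminant $6^{12}\Delta$. Rescaling by $u_0$ gives an integral equation for the same curve with discriminant $6^{12}\Delta/u_0^{12}$. By minimality $u_0$ divides $6$, so $\tau(u_0)\leq4$. \qed

\end{document}
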